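\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{theorem3}{Theorem 3}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\sss}{\mathfrak{s}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Sk}{\mathcal{N}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Poisson structures with complex semisimple isotropy]{The classification of Poisson structures around zeros with complex semisimple isotropy}
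\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the germs of smooth Poisson structures whose linear part is a complex semisimple Lie algebra of any rank, regarded as a real Lie algebra. The complete invariant is a Weyl-invariant Poisson structure on a Cartan subspace. We determine which of these occur, and when two of them give isomorphic germs. This describes all the non-linearizable structures with such a linear part, whose existence goes back to Weinstein \cite{Wein87}.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the local structure of a smooth Poisson manifold at a zero. By Weinstein's splitting theorem \cite{Wein83}, the whole local theory comes down to this case. The first invariant of a zero is its isotropy Lie algebra $\g$, and the basic problem is to describe all germs with a given $\g$.

Suppose that $\g$ is semisimple. Then there is only one formal germ \cite{Wein83} and only one analytic germ \cite{Conn84}. The smooth germ is unique when $\g$ is compact, by Conn's theorem \cite{Conn85,CF11}, and when $\g=\mathfrak{sl}_2(\C)$, by a theorem of M\u{a}rcu\c{t} and Zeiser \cite{MZ1,MZ2}. In real rank at least two the situation changes. Weinstein \cite{Wein87} produced non-linearizable germs by making the parameters of the principal series orbits fail to Poisson commute. To our knowledge, the germs have not been classified for any semisimple algebra of real rank at least two. We classify them for all complex semisimple algebras.

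The answer is suggested by the normal form theorem of Frejlich and M\u{a}rcu\c{t} \cite{FM}, according to which a Poisson structure is determined around a Poisson transversal by the values of the bivector along it. A Cartan subspace $\h\subset\g^*$ is a Poisson transversal away from the root hyperplanes. It is not one at the origin, and the nilpotent leaves other than the origin do not meet it. Nevertheless, the structure induced on $\h$ turns out to determine the germ on a full neighborhood of the origin.

\medskip

Let $K$ be a compact, simply connected Lie group, with maximal torus $T$ of dimension $r$ and Weyl group $W$. Let $\g=\kk\oplus i\kk$, as a real Lie algebra. Using the Killing form of $\kk$ we write $\g^*=\kk\times\kk$, and we put $\h=\ttt\times\ttt$. A point $h=(t,a)\in\h$ is also written $t+ia\in\ttt\otimes\C$. Let $\chi:\h\to\C^r$ be given by basic $W$-invariant complex polynomials, and set
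\[\cc_h:=\{\xi\in\ttt:\ \alpha(\xi)=0\text{ for all roots $\alpha$ with }\alpha(h)=0\}.\]
A germ at $0$ of a smooth $W$-equivariant map $\h\to\bigwedge^k\ttt$ is \textbf{admissible} if its Taylor series at each point $h$
\begin{itemize}
\item takes values in $\bigwedge^k\cc_h$, and
\item is a power series in the real and imaginary parts of $\chi-\chi(h)$.
\end{itemize}
Both conditions are empty off the root hyperplanes. For $k\geq1$ they force the map to be flat at $0$.

An \textbf{admissible Poisson structure} is a Poisson structure
\[\beta=\frac12\sum_{j,k=1}^r\beta_{jk}(t,a)\frac{\partial}{\partial a_j}\wedge\frac{\partial}{\partial a_k}\]
whose coefficient map $\h\to\bigwedge^2\ttt$ is admissible. An \textbf{admissible diffeomorphism} is a germ $(t,a)\mapsto(t,a+f(t,a))$ with $f:\h\to\ttt$ admissible. The automorphisms of the real algebra $\g$ that preserve $\kk$ and $\ttt$ induce a finite group $\Gamma$ on $\h$. It is generated by the symmetries of the root system and the complex conjugations of the simple factors. We call $\beta$ and $\beta'$ \textbf{equivalent} if $\beta'=g_*\varphi_*\beta$ for some $g\in\Gamma$ and some admissible diffeomorphism $\varphi$.

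\begin{theorem1}
Let $\g$ be a complex semisimple Lie algebra. The isomorphism classes of germs of smooth Poisson structures at a zero with isotropy algebra $\g$ are in one-to-one correspondence with the equivalence classes of admissible Poisson structures on $\h$. In suitable coordinates, the correspondence is restriction to $\h$.
\end{theorem1}

One may read this as a nonlinear Chevalley restriction theorem. For $r=1$ there is no nonzero $\beta$, and we recover the theorem of \cite{MZ1,MZ2}. For $r=2$ the invariant is a single function of four variables, up to admissible changes of coordinates.

The suitable coordinates are called \emph{adapted} below. Constructing them, and comparing two adapted germs, are formal problems along the strata of the cone of normal elements
\[\Sk:=\{(u,v)\in\kk\times\kk:\ [u,v]=0\}=K\cdot\h,\]
which we call the \emph{skeleton}. The passage from formal to smooth is our second result.

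\begin{theorem2}
In adapted coordinates, a Poisson germ with isotropy algebra $\g$ is determined up to isomorphism by its infinite jet along $\Sk$.
\end{theorem2}

The proof contracts a neighborhood of the origin onto $\Sk$, moving inside the leaves of the \emph{nonlinear} structure. The gradient flow of Kempf and Ness \cite{KN,Neeman} is not suitable, since it approaches the singular points of $\Sk$ at a polynomial rate while distorting exponentially. We replace it by a damped Newton flow, for which both rates are exponential. Apart from the Levi decomposition of Monnier and Zung \cite{MoZu}, which we quote, no Nash--Moser iteration is needed.

Several ideas come from earlier work. Retracting onto the normal elements is the method by which the Poisson cohomology of $\mathfrak{sl}_2(\C)$ is computed in \cite{MZ1}. The formal normalization is a version with parameters of the formal Levi decomposition \cite{Wade,DZ}. Our treatment of transversals follows the approach to \cite{FM} by Euler-like sections, due to Bursztyn, Lima and Meinrenken \cite{BLM}. The limit in the proof of Theorem 2 is a Dirac-geometric form of the wave operator proof of Sternberg's theorem \cite{Nelson}.

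We do not treat the other real semisimple algebras. The proof uses that $\kk$ is semisimple and that its complement in $\g$ is a second copy of the adjoint representation.

\section{Some basic properties of slices}

Put $M:=\g^*=\kk\times\kk$, with points $x=(u,v)$. All maps and tensors are smooth germs at $0$. A map is \emph{flat along} a set if its Taylor series vanishes at each point of the set. For $\xi,\eta\in\kk$ we write $u_\xi=\la u,\xi\ra$, $v_\eta=\la v,\eta\ra$ and $x_{\xi+i\eta}=u_\xi+v_\eta$. The linear Poisson structure is $\pi_\g$, and $X_f=\pi^\sharp(df)=\{f,\cdot\}$.

We regard a map $M\to\bigwedge^k\kk$ as a multivector field in the $v$-directions, and $\bigwedge^2\kk$ as the skew endomorphisms of $\kk$. A bivector is \textbf{$K$-normal} if it is of the form $\pi=\pi_\g+\gamma$, with $\gamma:M\to\bigwedge^2\kk$ equivariant and $\gamma=O(|x|^2)$. Explicitly,
\[\{u_\xi,u_\eta\}=u_{[\xi,\eta]},\quad\{u_\xi,v_\eta\}=v_{[\xi,\eta]},\quad\{v_\xi,v_\eta\}=-u_{[\xi,\eta]}+\la\gamma\xi,\eta\ra.\]
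Our starting point is the smooth Levi decomposition.

\begin{theorem3}[{\cite[Theorem 1.1]{MoZu}}]
Let $\pi$ be a smooth Poisson germ vanishing at $0$, let $\kk$ be a compact semisimple subalgebra of its isotropy algebra, and choose a $\kk$-invariant complement. After a smooth change of coordinates tangent to the identity, the brackets of the coordinates in $\kk$ with all the coordinates are linear.
\end{theorem3}

So every Poisson germ with isotropy algebra $\g$ can be made $K$-normal. Set
\[m:=[u,v],\qquad Q:=-\ad_u^2-\ad_v^2\geq0.\]
For a $K$-normal bivector we have
\begin{equation}\label{eq:ham}
X_{v_\xi}=\big([v,\xi],\,-[u,\xi]+\gamma\xi\big),\qquad dm(X_{v_\xi})=(Q+\ad_u\gamma)\xi.
\end{equation}

For $h\in\h$, let $\kk_h$ be its centralizer in $\kk$. Write $\kk_h=\cc\oplus\sss$, where $\cc=\cc_h$ is the center and $\sss$ is semisimple. Put $\mm:=\kk_h^\perp$ and $\lf:=\sss\oplus i\sss$. We call
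\[Z:=\kk_h\times\kk_h=C\times\lf^*,\qquad C:=\cc\times\cc,\]
a \textbf{slice}, and $C$ its \textbf{center}. There are finitely many slices, the smallest being $\h$ and the largest $M$. Let $N\subset K$ be the normalizer of $\kk_h$. Let $C^\circ\subset C$ consist of the points whose centralizer is exactly $\kk_h$, and put $\partial C:=C\setminus C^\circ$.

The slice $Z$ is the fixed set of the torus $\exp\cc$, and $\mm$ contains no nonzero vector fixed by this torus. For an equivariant $F:M\to\bigwedge^k\kk$, let $F_Z$ be the projection of $F|_Z$ to $\bigwedge^k\kk_h$. Along $Z$, an equivariant $\gamma$ preserves the decomposition $\kk_h\oplus\mm$. Hence a $K$-normal bivector $\pi$ induces a bivector $\pi_Z=\pi_\lf+\gamma_Z$ on $Z$. It satisfies $\{f,f'\}|_Z=\{f|_Z,f'|_Z\}$ for functions invariant under $\exp\cc$, so $[\pi_Z,\pi_Z]=[\pi,\pi]_Z$. In particular, a $K$-normal Poisson structure restricts to a Poisson structure $\pi_\h=\gamma_\h$ on $\h$.

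The sets $S=K\cdot C^\circ\cong K\times_NC^\circ$ are the \textbf{strata} of $\Sk$. We list them in an order in which $\dim C$ does not decrease, and write $\Sk_{<S}$ for the union of those preceding $S$. This set is closed and contains $\partial C$. Around $S$ we use the coordinates
\begin{equation}\label{eq:tube}
K\times_N(Z\times\mm)\to M,\qquad(k,y,n)\mapsto k\cdot\big(y+(-[v_c,n],[u_c,n])\big),
\end{equation}
where $(u_c,v_c)$ is the $C$-component of $y$. Let $d$ be the distance to $\partial C$, with $d=1$ if $C=0$. On $C^\circ$ the eigenvalues of $Q|_\mm$ are at least a constant times $d^2$. The differential of \eqref{eq:tube} is invertible there, with inverse $O(1/d)$.

By a \emph{jet} we always mean an infinite jet along a submanifold, with smooth coefficients. A jet along $S$, or along $C^\circ$ in $Z$, is \textbf{tempered} if each of its Taylor coefficients at the points of $C^\circ$ is $O(d^{-k})$ for some $k$. It is \textbf{negligible} if each is $O(d^k)$ for all $k$. Tempered jets form a ring closed under differentiation, in which the negligible ones form an ideal. The coordinates \eqref{eq:tube} and their inverse are tempered. A smooth map that is flat along $\partial C$ has a negligible jet.

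Suppose that for each slice $Z$ we are given a jet $G^Z$ along $C$ in $Z$, with values in $\bigwedge^k\kk_h$. We call this family \textbf{coherent} if it is equivariant under the elements of $K$ that map a slice to a slice, and if, for $Z\subset Z'$, the Taylor series of $G^Z$ and $(G^{Z'})_Z$ agree at the points of the center $C'$ of $Z'$.

\begin{lemma}\label{lem:ext}
Consider equivariant maps $F:M\to\bigwedge^k\kk$, with $k\geq0$.
\begin{enumerate}
\item A negligible equivariant jet along $S$ is the jet of some $F$ that is flat along $\Sk_{<S}$. A negligible $N$-equivariant jet along $C$ in $Z$, with values in $\bigwedge^k\kk_h$, is the jet of $F_Z$ for such an $F$.
\item Every coherent family consists of the jets of the $F_Z$, for some $F$.
\item If the jet along $S$ in \textup{(1)} has zero restriction to $Z$, we can require in addition that $F_{Z'}$ be flat along $C'$ for every slice $Z'$.
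\end{enumerate}
\end{lemma}

\begin{proof}
Extend the jet by zero over $\Sk_{<S}$. We check that this is a Whitney field. All the sets involved are semialgebraic. By \L ojasiewicz's inequality there are $c,p>0$ such that each point of $S\cup\Sk_{<S}$ within distance $c\,d(x)^p$ of $x\in S$ lies in $S$, in the same chart \eqref{eq:tube} as $x$. For such pairs Whitney's condition follows from Taylor's formula in the chart. For all other pairs $x,x'$, both jets are $O(|x-x'|^j)$ for every $j$. Whitney's extension theorem and averaging over $K$ give the first claim in (1). For the second, extend the jet so that it is equivariant and independent of $n$.

For (2), start with $F=0$ and go through the strata in order. On reaching $Z$, coherence shows that $G^Z-F_Z$ is flat along $\partial C$. By (1), we can remove this difference without changing $F$ along the earlier strata. For (3), apply the same procedure to the zero family, starting from the map given by (1) and from the stratum after $S$.
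\end{proof}

\section{The local model}

A formal series on $Z=C\times\lf^*$ at a point of $C$ is called \emph{invariant} if it is annihilated by the coadjoint action of $\lf$. These are the series in the coordinates of $C$ and in the real and imaginary parts of the invariant polynomials of $\sss\otimes\C$. By Chevalley's theorem they are determined by their restrictions to $\h$. At $h\in C^\circ$, these restrictions are exactly the series in the real and imaginary parts of $\chi-\chi(h)$, because $\h/W_h\to\h/W$ is a local isomorphism there.

\begin{definition}
An equivariant map $F:M\to\bigwedge^k\kk$ is \textbf{adapted} if, for every slice $Z$, the jet of $F_Z$ along $C$ is invariant and takes values in $\bigwedge^k\cc$. A bivector is \textbf{adapted} if it is of the form $\pi_\g+\gamma$ with $\gamma$ adapted.
\end{definition}

Thus the local model on each slice is, to infinite order along the center, the sum of $\pi_\lf$ and a bivector on $C$ that depends on the Casimirs of $\lf$. Taking $Z=M$ shows that $\gamma$ is flat at $0$. A $K$-normal \emph{Poisson} structure is adapted as soon as
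\begin{equation}\label{eq:A}
\gamma_Z\,\xi\ \text{ is flat along $C$, for all $\xi\in\sss$ and all slices $Z$.}
\end{equation}
Indeed, \eqref{eq:A} says that the Hamiltonian vector fields of the $x_\zeta$, $\zeta\in\lf$, are formally the linear ones. The Jacobi identity then makes the brackets $\{v_\xi,v_\eta\}$ with $\xi,\eta\in\cc$ invariant.

\begin{lemma}\label{lem:res}
Restriction $F\mapsto F_\h$ sends the adapted maps onto the admissible ones. The jet of $F_Z$ along $C$ is determined by $F_\h$.
\end{lemma}

\begin{proof}
Only surjectivity needs proof. Let $f$ be admissible. Its jet along $C$ in $\h$ takes values in $\bigwedge^k\cc$ and has a unique invariant extension $G^Z$. This holds over $C^\circ$ by definition, and over $C$ by continuity, since it is a fixed linear condition on each homogeneous term.

An element of $K$ that maps one slice to another is the product of an element of $\exp\kk_h$ and an element normalizing $T$. So the family $G^Z$ is equivariant. If $Z\subset Z'$, then $(G^{Z'})_Z$ is an invariant extension of the Taylor series of $f$ at each point of $C'$, so it agrees with $G^Z$ there. Now apply Lemma \ref{lem:ext}(2).
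\end{proof}

We will use the following form of Whitehead's lemmas. Let $\mathcal{V}$ be a finite-dimensional $\lf$-module, and let $c$ be a cocycle of degree $1$ or $2$ that vanishes when one argument lies in $\sss$. In degree $1$, $c$ is the coboundary of an $\sss$-invariant vector. In degree $2$, $c=\partial b$ for a cochain $b$ vanishing on $\sss$. To see the latter, take any primitive. Its restriction to $\sss$ is a cocycle, hence the coboundary of a vector, and we subtract the coboundary of that vector. When $\mathcal{V}$ is a symmetric power of $\lf$, the primitive can be chosen linearly in $c$ and, by averaging, $N$-equivariantly.

\begin{lemma}\label{lem:adapt}
Every Poisson germ with isotropy algebra $\g$ is isomorphic to an adapted one.
\end{lemma}

\begin{proof}
Start from a $K$-normal structure, and suppose that \eqref{eq:A} holds for the strata preceding $S$. At a point of $\partial C$, with slice $Z'\supset Z$, the Taylor series of $\gamma_{Z'}$ takes values in $\bigwedge^2\cc'\subset\bigwedge^2\cc$. So the errors $\gamma_Z\xi$, $\xi\in\sss$, are flat along $\partial C$.

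Let $I$ be the ideal of $C$ in the ring of jets along $C$ in $Z$. Neither $\bigwedge^2\sss$ nor $\sss\otimes\cc$ has $\sss$-invariant vectors. Hence $I$ is a Poisson ideal, and $\{I^j,I^k\}\subset I^{j+k-1}$.

We first normalize the linear terms. For a simple algebra $\sss_j$, the bracket is the only equivariant map $\bigwedge^2\sss_j\to\sss_j$ up to scale \cite{Kostant}. So, modulo $I^2$, the coordinates of different simple factors of $\sss$ commute, and on each factor
\[\{v_\xi,v_\eta\}=p\,u_{[\xi,\eta]}+q\,v_{[\xi,\eta]}.\]
Here $p,q$ are functions on $C$ with $p(0)=-1$ and $q(0)=0$. On this factor, replace $v$ by $(-p-q^2/4)^{-1/2}(v-qu/2)$. Then $\{x_\zeta,x_{\zeta'}\}=x_{[\zeta,\zeta']}$ modulo $I^2$, for all $\zeta,\zeta'\in\lf$.

Now $\lf$ acts on $I^k/I^{k+1}=C^\infty(C)\otimes S^k\lf$ through the adjoint action on the second factor. Suppose that $\{x_\zeta,x_{\zeta'}\}-x_{[\zeta,\zeta']}$ lies in $I^k$, with $k\geq2$. Its leading term is a $2$-cocycle that vanishes when an argument is in $\sss$. Write it as $\partial b$ with $b|_\sss=0$, and replace $x_\zeta$ by $x_\zeta-b(\zeta)$. This moves the error into $I^{k+1}$. In the limit, the $x_\zeta$ satisfy the relations of $\lf$.

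Next let $\eta\in\cc$. If $\{x_\zeta,v_\eta\}\in I^k$ for all $\zeta\in\lf$, with $k\geq1$, the leading term is a $1$-cocycle vanishing on $\sss$. Subtracting its primitive from $v_\eta$ moves the error into $I^{k+1}$. In the limit, $v_\eta$ commutes with all the $x_\zeta$.

Altogether we have an $N$-equivariant formal change of coordinates $(u,v)\mapsto(u,v+G)$ along $C$ that achieves \eqref{eq:A} for $Z$. At each step the correction and the new errors are flat along $\partial C$, because the previous errors were. So $G$ is negligible. Extend it to a map $F$ by Lemma \ref{lem:ext}(1). The diffeomorphism $(u,v+F)$ is tangent to the identity at $0$, preserves $K$-normality, and changes nothing along the earlier strata. This completes the induction.
\end{proof}

Adapted coordinates are not unique. The next two lemmas describe the ambiguity.

\begin{lemma}\label{lem:moment}
Let $\pi$ be a Poisson germ vanishing at $0$. Let $\mu,\mu':M\to\kk^*$ be Poisson maps that vanish at $0$ and have the same differential there. Then $\mu'\circ\Theta=\mu$ for an automorphism $\Theta$ of $\pi$ tangent to the identity.
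\end{lemma}

\begin{proof}
By \cite{CM} and \cite[Section 4]{FM}, a Poisson spray gives a dual pair
\[(M,\pi)\stackrel{\mathsf s}{\longleftarrow}(\Sigma,\Omega)\stackrel{\mathsf t}{\longrightarrow}(M,-\pi)\]
on a neighborhood $\Sigma$ of the zero section in $T^*M$. The pullbacks of the graph of $\pi$ by $\mathsf s$ and by $\mathsf t$ differ by the gauge transformation by $\Omega$. At the point $o$ of the zero section over $0$ we have $d\mathsf s=d\mathsf t$, since $\pi(0)=0$. The common kernel is Lagrangian.

The map $\mathsf s^*\mu-\mathsf t^*\mu'$ is a moment map, and it vanishes at $o$ together with its differential. As $K$ is compact and simply connected, it generates a $K$-action near $o$, which is linear in equivariant Darboux coordinates. The Lagrangian subspace $\ker d_o\mathsf s$ is invariant, so it has an invariant Lagrangian complement $\Lambda$. The moment map is quadratic in these coordinates and vanishes on $\Lambda$. Hence $\Theta:=\mathsf t\circ(\mathsf s|_\Lambda)^{-1}$ satisfies $\mu'\circ\Theta=\mu$, and it is tangent to the identity. It is Poisson because $\Omega|_\Lambda=0$.
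\end{proof}

\begin{lemma}\label{lem:invariance}
Let $\pi$ be an adapted Poisson structure. The restrictions to $\h$ of the adapted Poisson structures isomorphic to $\pi$ are exactly the structures equivalent to $\pi_\h$.
\end{lemma}

\begin{proof}
An automorphism of $\g$ preserving $\kk$ and $\ttt$ is an automorphism of $\kk$, combined with the conjugation of some simple factors. It therefore preserves adaptedness.

Let $\varphi=(t,a+f)$ be admissible. Extend $f$ to an adapted map $F$ by Lemma \ref{lem:res}, and put $\Phi=(u,v+F)$. To infinite order along $C$, the map $\Phi|_Z$ fixes the $x_\zeta$, $\zeta\in\lf$, and changes the coordinates of $C$ by invariant series. So $\Phi_*\pi$ satisfies \eqref{eq:A}, and it restricts to $\varphi_*\pi_\h$. Thus every equivalent structure occurs.

Conversely, let $\Phi$ be an isomorphism from $\pi$ to an adapted $\pi'$. Every automorphism of $\g$ is an inner one composed with one preserving $\kk$ and $\ttt$. Inner automorphisms are the differentials of compositions of Hamiltonian flows of linear functions. So, up to the action of $\Gamma$, we may assume that $\Phi$ is tangent to the identity. By Lemma \ref{lem:moment} we may also assume that $\Phi^*u=u$. Then $\Phi$ is equivariant, and it preserves each slice and its center.

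We now arrange, one stratum at a time, that $(\Phi|_Z)^*x_\zeta=x_\zeta$ to infinite order along $C$, for all $\zeta\in\lf$. If this holds for the earlier strata, the difference is flat along $\partial C$. Both families of functions satisfy the relations of $\lf$ as jets along $C$, and they agree for $\zeta\in\sss$. Modulo $I^2$, they differ at each point of $C$ by an automorphism of $\lf$ that fixes $\sss$ and is close to the identity. Such an automorphism is the identity.

If the families agree modulo $I^k$, with $k\geq2$, their difference modulo $I^{k+1}$ is a $1$-cocycle vanishing on $\sss$. It equals $\zeta\mapsto\{x_\zeta,f_k\}$ for a negligible $N$-invariant $f_k\in I^k$. Precomposing with the formal Hamiltonian flow of $f_k$ removes it. Since $\{I^j,I^k\}\subset I^{j+k-1}$, the Campbell--Hausdorff formula combines all these flows into the time-one flow of a single negligible $N$-invariant jet in $I^2$. Extend this jet to a $K$-invariant function by Lemma \ref{lem:ext}(1), and precompose $\Phi$ with its time-one flow. This flow preserves $\pi$ and $u$, and is the identity to infinite order along $\Sk_{<S}$.

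At the end, $\Phi=(u,v+F)$, and the $\sss$-component of $F_Z$ is flat along $C$. For $\eta\in\cc$, the jet of $(\Phi|_Z)^*v_\eta$ commutes with all the $x_\zeta$, so it is invariant. Thus $F$ is adapted, and $\Phi|_\h$ is an admissible diffeomorphism taking $\pi_\h$ to $\pi'_\h$.
\end{proof}

\section{The normal form theorem}

It remains to show that an adapted Poisson structure is determined by its restriction to $\h$, and that every admissible restriction occurs. Both facts are proved with flows. Since we need them for existence too, we construct the flows for adapted bivectors that need not be Poisson.

\subsubsection*{The contraction onto the skeleton}

Let $\pi=\pi_\g+\gamma$ be an adapted bivector. Near the root hyperplanes $Q$ degenerates, while $\gamma$ does not vanish. The following lemma shows that $\gamma$ nevertheless does not interfere with the degenerate directions. Let $\J$ be the ideal of smooth functions generated by the components of $m$. Below, $w$ stands for either $u$ or $v$.

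\begin{lemma}\label{lem:module}
There are identities of the following forms, with smooth coefficients:
\begin{enumerate}
\item $\ad_w\gamma=BQ+G$, where $B(0)=0$ and $G$ has entries in $\J$ and is $O(|x||m|)$;
\item $\gamma\ad_\eta\ad_w=QB+B'Q+G$ for each $\eta\in\kk$, where $G$ has entries in $\J$;
\item $\gamma m=Qb+b'$, where $b$ has entries in $\J$ and $b'$ has entries in $\J^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each statement says that a smooth vector-valued function lies in a module generated by finitely many polynomial ones. By Malgrange's theorem \cite[Chapter VI]{Mal}, this holds if, at every point, its Taylor series lies in the corresponding module over formal power series. In (1) we multiply the generators by the coordinate functions. This changes nothing away from $0$, and at $0$ the Taylor series of $\gamma$ vanishes.

Off $\Sk$ there is nothing to check. By equivariance, it suffices to work at a point $h\in C^\circ$, on the submanifold $k=1$ of the chart \eqref{eq:tube}. There
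\[m=m(y)+m'+O(|n|^2),\]
where $m(y)\in\sss$, and $m'\in\mm$ is linear in $n$ and equals $-Qn$ at $y=h$. As $Q(h)$ is invertible on $\mm$, the components of $n$ lie in $\J$. Hence so do those of $m(y)$.

For (1) and (2) we may therefore put $n=0$. Then $\gamma$, $\ad_w$ and $Q$ preserve $\kk_h\oplus\mm$, and $Q$ is invertible on $\mm$. A block with source $\mm$ is of the form $BQ$, and a block with target $\mm$ is of the form $QB$. The blocks from $\kk_h$ to $\kk_h$ vanish formally, because $\gamma$ maps $\kk_h$ to $\cc$ and annihilates $\sss=[\kk_h,\kk_h]$. For (2), note that the component of $\eta$ in $\mm$ does not contribute to this block.

For (3), we have $\gamma(y)m(y)=0$ formally, and $\gamma(y)m'=Q(y)b$ with $b=O(|n|)$. All the remaining terms of $\gamma m-Qb$ lie in $\J^2$.
\end{proof}

The next inequality is a relative of Neeman's gradient inequality \cite{Neeman}.

\begin{lemma}\label{lem:ineq}
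There is a constant $c_0$ such that, for all $x\in M$ and all $\eps>0$,
\[\la m,Q(Q+\eps)^{-1}m\ra\geq\tfrac34|m|^2-c_0\,\eps|m|.\]
\end{lemma}

\begin{proof}
We first show that, for unit vectors $\xi\in\kk$,
\begin{equation}\label{eq:gap}
\la m,\xi\ra\leq\tfrac14|m|+c_0\la Q\xi,\xi\ra.
\end{equation}
We may assume that $\xi\in\ttt$. By compactness, there is a finite set of unit vectors in $\ttt$ such that each $\xi$ satisfies, for one of them, say $\xi'$,
\[|\xi-\xi'|\leq\tfrac14\quad\text{and}\quad|\alpha(\xi)|\geq\tfrac12|\alpha(\xi')|\ \text{ for all roots }\alpha.\]
Since the nonzero $|\alpha(\xi')|$ are bounded below, $|\alpha(\xi')|\leq c_0\,\alpha(\xi)^2$. Decomposing $u$ and $v$ into real root spaces, we find
\[\la m,\xi'\ra\leq\sum_{\alpha>0}|\alpha(\xi')||u_\alpha||v_\alpha|\leq c_0\sum_{\alpha>0}\alpha(\xi)^2\big(|u_\alpha|^2+|v_\alpha|^2\big)=c_0\la Q\xi,\xi\ra.\]
This gives \eqref{eq:gap}.

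Now let $m\neq0$ and $\eta=\eps(Q+\eps)^{-1}m$. Then $|\eta|\leq|m|$ and $\la Q\eta,\eta\ra\leq\eps|m||\eta|$. Applying \eqref{eq:gap} to $\eta/|\eta|$ gives $\la m,\eta\ra\leq\frac14|m|^2+c_0\eps|m|$. The lemma follows, as $Q(Q+\eps)^{-1}m=m-\eta$.
\end{proof}

\begin{lemma}[Contraction Lemma]\label{lem:contract}
There are $K$-invariant $1$-forms $\sigma_\tau$, $\tau\geq0$, vanishing at the points of $\Sk$, and a ball $U$ around $0$, with the following properties. The flow $\psi_\tau$ of $\pi^\sharp\sigma_\tau$ is defined on $U$ for all $\tau\geq0$, and
\[\operatorname{dist}(\psi_\tau(x),\Sk)=O(e^{-\tau/8}).\]
Each derivative of $\sigma_\tau$, $\psi_\tau$ and $(d\psi_\tau)^{-1}$ grows at most exponentially in $\tau$. All bounds are uniform in $x\in U$.
\end{lemma}

\begin{proof}
For a small $\eps_0>0$, to be chosen in Step 2, put
\[\eps:=\eps_0e^{-\tau/4},\qquad R:=(Q+\eps)^{-1},\qquad\xi:=-Rm,\qquad\sigma_\tau:=\la\xi,dv\ra.\]
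By \eqref{eq:ham}, $V:=\pi^\sharp\sigma_\tau=([v,\xi],-[u,\xi]+\gamma\xi)$. We have
\[\|R\|\leq\eps^{-1},\qquad\|QR\|\leq1,\qquad\|\ad_wR^{1/2}\|=\|R^{1/2}\ad_w\|\leq1.\]
Put $c_1:=4c_0+1$. We work in the region $|m|\leq c_1\eps$ of a fixed small ball $U_1$. The implied constants below do not depend on $\eps\leq1$. In this region
\[\xi=O(1),\qquad\ad_w\xi=O(\eps^{1/2}),\qquad Q\xi=O(\eps).\]

\underline{Step 1: the region is preserved}. Along the flow, $\dot m=-QRm-\ad_u\gamma Rm$. By Lemma \ref{lem:module}(1), the last term is $O(|x||m|)$, so its norm is at most $\frac14|m|$ if $U_1$ is small. Lemma \ref{lem:ineq} gives
\[\frac{d}{d\tau}|m|\leq-\frac12|m|+c_0\eps,\qquad\text{hence}\qquad\frac{d}{d\tau}\frac{|m|}{\eps}\leq-\frac14\frac{|m|}{\eps}+c_0.\]
The right side is negative when $|m|=c_1\eps$. So a trajectory stays in the region for as long as it stays in $U_1$.

\underline{Step 2: the speed}. Equivariance of $\gamma$ gives $[\ad_u,\gamma]=d\gamma(0,m)$ and $[\ad_v,\gamma]=d\gamma(-m,0)$, and both are $O(\eps)$. Therefore
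\[[\gamma,R]=R[Q,\gamma]R=\sum_w\big(R\ad_w\,O(\eps)\,R+R\,O(\eps)\ad_wR\big),\]
which implies
\begin{equation}\label{eq:comm}
[\gamma,R]=O(\eps^{-1/2}),\qquad[\gamma,R]\ad_w=O(1).
\end{equation}
By Lemma \ref{lem:module}(3), $R\gamma m=O(\eps)$. So $\gamma\xi=-R\gamma m-[\gamma,R]m=O(\eps^{1/2})$, and $V=O(\eps^{1/2})$.

The length of a trajectory after time $\tau$ is thus $O(\eps_0^{1/2}e^{-\tau/8})$. Choose $\eps_0$ so that the total length is less than half the radius of $U_1$. Choose $U$ inside the ball of half that radius, and so small that $|m|\leq c_1\eps_0$ on $U$. Trajectories from $U$ then exist for all time and converge to points where $m=0$. This proves the estimate for the distance.

\underline{Step 3: the derivative of $V$ is bounded}. Differentiate $(Q+\eps)\xi=-m$ in a unit direction $(u',v')$. We get
\[\xi'=-R\big(\ad_up+\ad_vq+z\big),\]
where $p=v'-[u',\xi]$ and $q=-u'-[v',\xi]$ are bounded, and
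\[z=-\ad_{u'}\ad_u\xi-\ad_{v'}\ad_v\xi=O(\eps^{1/2}).\]
It follows that $\ad_w\xi'=O(1)$. The only other term of $dV$ that is not obviously bounded is $\gamma\xi'$. By \eqref{eq:comm} we may replace $\gamma R$ by $R\gamma$ in it. The transpose of Lemma \ref{lem:module}(1) gives $R\gamma\ad_w=O(1)$. Lemma \ref{lem:module}(2) gives
\[R\gamma\ad_\eta\ad_w\xi=RQB\xi+RB'Q\xi+RG\xi=O(1),\]
so $R\gamma z=O(1)$. Hence $dV=O(1)$.

By Gronwall's inequality, $d\psi_\tau$ and its inverse grow at most exponentially. The derivatives of order $k$ of $\xi$, and hence of $\sigma_\tau$ and $V$, are $O(\eps^{-k-1})$. Each higher derivative of $\psi_\tau$ solves a linear equation with coefficient $dV$, whose inhomogeneous term is a polynomial in derivatives of $V$ and lower derivatives of $\psi_\tau$. Induction on the order finishes the proof.
\end{proof}

\subsubsection*{Flows of Dirac structures}

Write $L_\pi=\{\pi^\sharp\theta+\theta\}\subset TM\oplus T^*M$ for the graph of a bivector. We use the bracket $[X+\theta,X'+\theta']=[X,X']+\mathcal{L}_X\theta'-\iota_{X'}d\theta$. The Courant tensor of $L_\pi$ is a fixed nonzero multiple of $[\pi,\pi]$.

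Let $\sigma_\tau$ be a time-dependent $1$-form, let $\psi_\tau$ be the flow of $\pi^\sharp\sigma_\tau$, and set
\[\Psi_\tau(X+\theta):=\psi_\tau^*X+\psi_\tau^*\theta-\iota_{\psi_\tau^*X}\,\omega_\tau,\qquad\omega_\tau:=\int_0^\tau\psi_s^*d\sigma_s\,ds.\]
The map $\Psi_\tau$ preserves the bracket and the pairing. For every section $\ell$,
\begin{equation}\label{eq:gen}
\frac{d}{d\tau}\Psi_\tau\ell=\Psi_\tau[\pi^\sharp\sigma_\tau+\sigma_\tau,\ell].
\end{equation}
Recall that the velocity of a path of Lagrangian subbundles is a skew form on the moving subbundle.

\begin{lemma}\label{lem:flow}
With this notation:
\begin{enumerate}
\item The velocity of $\Psi_\tau L_\pi$, evaluated on the transforms of $\pi^\sharp\theta+\theta$ and $\pi^\sharp\theta'+\theta'$, is a fixed multiple of $\psi_\tau^*\big([\pi,\pi](\sigma_\tau,\theta,\theta')\big)$.
\item Let $\pi,\pi'$ be Poisson, and suppose that $\Psi_\tau L_{\pi'}$ is the graph of a bivector $\pi'_\tau$. Let $\nu_\tau$ be the $1$-form component of $\Psi_\tau(\pi^\sharp\sigma_\tau+\sigma_\tau)$. Then the flow of $(\pi'_\tau-\pi)^\sharp\nu_\tau$ carries $\pi'$ to $\pi'_\tau$.
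\item If $\pi$ is $K$-normal and $\sigma_\tau$ is $K$-invariant, then $\Psi_\tau$ commutes with $K$ and fixes the sections $X_{u_\xi}+du_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:gen} and the definition of the Courant tensor.

In (2), part (1) gives $\Psi_\tau L_\pi=L_\pi$. So the transform of $\pi^\sharp\sigma_\tau+\sigma_\tau$ is
\[\pi^\sharp\nu_\tau+\nu_\tau=\big((\pi'_\tau)^\sharp\nu_\tau+\nu_\tau\big)-(\pi'_\tau-\pi)^\sharp\nu_\tau.\]
By \eqref{eq:gen}, $\Psi_\tau L_{\pi'}$ moves by bracketing with this section. The first summand is a section of the Dirac structure $\Psi_\tau L_{\pi'}$ itself, so it does not move it. Hence $\frac{d}{d\tau}\pi'_\tau$ is minus the Lie derivative of $\pi'_\tau$ along $(\pi'_\tau-\pi)^\sharp\nu_\tau$, as claimed.

In (3), $[X_{u_\xi}+du_\xi,\pi^\sharp\sigma_\tau+\sigma_\tau]=0$ by invariance. Both sections lie in $L_\pi$, so their pairing vanishes, and the bracket in the opposite order is zero too. Now use \eqref{eq:gen}.
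\end{proof}

\begin{theorem2}[Detailed version]
Let $\pi$ be an adapted bivector.
\begin{enumerate}
\item[(a)] If $\pi$ and $\pi'$ are Poisson and $\pi'-\pi$ is flat along $\Sk$, then $\pi'$ is isomorphic to $\pi$.
\item[(b)] If $[\pi,\pi]$ is flat along $\Sk$, there is an adapted Poisson structure with the same jet as $\pi$ along $\Sk$.
\end{enumerate}
\end{theorem2}

\begin{proof}
Use the forms $\sigma_\tau$ of Lemma \ref{lem:contract}. Call a family on $U$ \emph{rapidly decreasing} if each of its derivatives is $O(e^{-k\tau})$ for all $k$. If $F$ is flat along $\Sk$, then $F\circ\psi_\tau$ is rapidly decreasing. It is also flat along $\Sk$, since $\psi_\tau$ fixes $\Sk$ pointwise. The matrix of $\Psi_\tau$, its inverse and all their derivatives grow at most exponentially.

(a) The frame $\Psi_\tau(\pi'^\sharp dx_j+dx_j)$ of $\Psi_\tau L_{\pi'}$ differs from the frame $\Psi_\tau(\pi^\sharp dx_j+dx_j)$ of $L_\pi$ by a rapidly decreasing family that vanishes at $0$. So, on a smaller ball and for all $\tau\geq0$, the subbundle $\Psi_\tau L_{\pi'}$ is the graph of a bivector $\pi'_\tau$, and $\pi'_\tau-\pi$ is rapidly decreasing. The vector field in Lemma \ref{lem:flow}(2) is then rapidly decreasing and vanishes at $0$. Its flow exists near $0$ for all time, and converges with all derivatives to the germ of a diffeomorphism. The limit carries $\pi'$ to $\pi$.

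(b) By Lemma \ref{lem:flow}(1), the path $\Psi_\tau L_\pi$, viewed as a path of maps into the Lagrangian Grassmannian, has a rapidly decreasing velocity that is flat along $\Sk$. It converges with all derivatives to a Lagrangian subbundle $L$ with the same jet as $L_\pi$ along $\Sk$. In particular, $L$ is the graph of a bivector near $0$. The Courant tensor of $\Psi_\tau L_\pi$ is the transform of that of $L_\pi$, so it tends to zero, and this bivector is Poisson. It is $K$-normal by Lemma \ref{lem:flow}(3). It is adapted because this condition involves only the jet along $\Sk$.
\end{proof}

\subsubsection*{From the slices to the skeleton}

Along $C^\circ$ the slice is a Poisson transversal, so it should determine the structure in the remaining directions. We need this formally, equivariantly, and with control near $\partial C$.

\begin{lemma}\label{lem:transversal}
Let $\pi$ be an adapted bivector, and let $S\neq\{0\}$ be a stratum with slice $Z$.
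\begin{enumerate}
\item[(a)] Let $\pi$ and $\pi'$ be adapted Poisson structures with $\pi'-\pi$ flat along $\Sk_{<S}$ and $\pi'_Z-\pi_Z$ flat along $C$. Then there is a negligible equivariant $\kk$-valued jet $F$ along $S$, with $F_Z=0$, such that $(u,v+F)$ carries the jet of $\pi'$ to that of $\pi$.
\item[(b)] Suppose that $[\pi,\pi]$ is flat along $\Sk_{<S}$ and $[\pi_Z,\pi_Z]$ is flat along $C$. Then there is a negligible equivariant $\bigwedge^2\kk$-valued jet $G$ along $S$, with $G_Z=0$, such that $\pi+G$ is a Poisson jet.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with jets along $S$, in a small ball. Let $i:Y\to M$ be the submanifold $n=0$ of the chart \eqref{eq:tube}, that is, the germ of $K\cdot Z$ along $S$.

\underline{Step 1: an Euler-like section}. For $y\in Z$, define $A_y:\mm\to\mm$ by $A_y\xi=dn(X_{v_\xi})$. At $y\in C^\circ$, formula \eqref{eq:ham} and Lemma \ref{lem:module}(1) give
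\[-QA_y\xi=(Q+\ad_u\gamma)\xi=(1+B)Q\xi,\]
with $B$ small. So $A_y$ has a tempered inverse. Define a tempered invariant $1$-form by $\sigma=\la k\cdot A_y^{-1}n,dv\ra$ at the point $(k,y,n)$. It vanishes at the points of $Y$. The vector field $E:=\pi^\sharp\sigma$ vanishes on $Y$ and induces the Euler vector field on the normal bundle of $Y$.

Apply Lemma \ref{lem:flow} to the constant family $-\sigma$, and write $\kappa_\lambda$ and $\omega_\lambda$ for $\psi_\tau$ and $\omega_\tau$, where $\lambda=e^{-\tau}$. If $I_Y$ is the ideal of $Y$, the operator $E(E-1)\cdots(E-j+1)$ takes values in $I_Y^j$. Modulo $I_Y^j$, the operator $\kappa_\lambda^*=\lambda^E$ is therefore a polynomial in $\lambda$ and $E$. So each Taylor coefficient of $\kappa_\lambda$ is a polynomial in $\lambda$ with tempered coefficients, and $\kappa_0$ is a retraction onto $Y$. Since $\sigma\circ\kappa_0=0$, the form
\[\omega_\lambda=-\int_\lambda^1\kappa_s^*d\sigma\,\frac{ds}{s}\]
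is also polynomial in $\lambda$ in each order, with tempered coefficients.

\underline{Step 2: the limit $\lambda\to0$}. Let $\rho$ be a bivector with $\rho-\pi$ negligible. The transform of $L_\rho$ is
\[L_\rho^\lambda=\{X+\kappa_\lambda^*\theta-\iota_X\omega_\lambda:\ d\kappa_\lambda X=\rho^\sharp\theta\},\]
and this formula makes sense for $\lambda=0$ as well. Consider the square matrix
\[\mathcal{M}_\lambda(X,\theta):=\big(d\kappa_\lambda X-\rho^\sharp\theta,\ \kappa_\lambda^*\theta-\iota_X\omega_\lambda\big).\]
We claim that $\det\mathcal{M}_\lambda=1$ at the points of $Y$ when $\rho=\pi$.

At such a point, let $D:TM\to T^*M$ be the derivative of $\sigma$. Then $P=\pi^\sharp D$ is a projection with kernel $TY$, and $D=DP$. With $l=1-\lambda$ we have
\[d\kappa_\lambda=1-lP,\qquad-\iota_X\omega_\lambda=\big(l(D-D^*)+l^2D^*P\big)X.\]
Using $P^*=-D^*\pi^\sharp$, we obtain
\[\mathcal{M}_\lambda\big(X+\pi^\sharp\theta,\ (1-lD\pi^\sharp)\theta\big)=\big(d\kappa_\lambda X,\ \theta-\iota_X\omega_\lambda\big).\]
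Since $\det(1-lD\pi^\sharp)=\det(1-l\pi^\sharp D)=\det d\kappa_\lambda$, the claim follows for $\lambda>0$. It holds for $\lambda=0$ by continuity.

For general $\rho$ the determinant on $S$ is $1$ plus a negligible term, so $\mathcal{M}_\lambda$ has a tempered inverse. Hence $L_\rho^\lambda$ is the graph of a tempered bivector $\rho_\lambda$, smooth in $\lambda\in[0,1]$, and $\rho_\lambda-\pi_\lambda$ is negligible. These bounds, and those for the $\lambda$-derivatives, are uniform in $\lambda$. If $\rho$ is $K$-normal, Lemma \ref{lem:flow}(3) shows that $\rho_\lambda-\rho$ is equivariant and has only $v$-components.

\underline{Step 3: the structure at $\lambda=0$}. The subbundle $L_\rho^0$ is the gauge transform by $\omega_0$ of the pullback under $\kappa_0$ of
\[i^!L_\rho=\{\rho^\sharp\theta+i^*\theta:\ \rho^\sharp\theta\in TY\}.\]
Let $\rho$ be $K$-normal. Along $Z$, this bundle contains the elements $X_{u_\xi}+i^*du_\xi$ with $\xi\in\mm$. It also contains the elements $\rho_Z^\sharp\theta+i^*\theta$, where $\theta\in T^*Z$ is extended by zero on $\mm\times\mm$. By a dimension count, these elements span it. There are three consequences.
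\begin{itemize}
\item $\rho_0$ depends only on $\rho_Z$.
\item $\rho_0$ is Poisson if $\rho_Z$ is. Indeed, the Courant tensor of $i^!L_\rho$ is induced by $[\rho,\rho]$, which is annihilated by the $du_\xi$ and equals $[\rho_Z,\rho_Z]$ on $T^*Z$.
\item $(\rho_0)_Z=\rho_Z$, because $\kappa_0$ fixes $Y$ and $i^*\omega_0=0$.
\end{itemize}

\underline{Step 4: conclusion}. In case (a) we have $\pi_\lambda=\pi$ for all $\lambda$, and $\pi'_0=\pi$ by Step 3. The generator of the flow is autonomous and isotropic, so it is fixed by its own flow. By Lemma \ref{lem:flow}(2), the flow in the parameter $\lambda$ of
\[\lambda^{-1}(\pi'_\lambda-\pi)^\sharp\sigma\]
carries $\pi'_1=\pi'$ to $\pi'_\lambda$. This vector field is smooth up to $\lambda=0$. It is negligible and invariant, it has only $v$-components, and it vanishes on $Y$. Integrating it from $\lambda=1$ to $\lambda=0$ amounts to solving linear differential equations with negligible coefficients, one order at a time. The result is the required map $(u,v+F)$.

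In case (b), put $G:=\pi_0-\pi$. By Step 3, $\pi+G$ is Poisson and $G_Z=0$. By Lemma \ref{lem:flow}(1), $\partial_\lambda\pi_\lambda$ is a contraction of the negligible jet $[\pi,\pi]\circ\kappa_\lambda$ with $\lambda^{-1}\sigma\circ\kappa_\lambda$ and with entries of $\mathcal{M}_\lambda^{-1}$. These last factors are tempered, uniformly in $\lambda$. So $G$ is negligible.
\end{proof}

\begin{theorem1}[Detailed version]
Let $\g$ be a complex semisimple Lie algebra.
\begin{enumerate}
\item[(a)] Every smooth Poisson germ with isotropy algebra $\g$ is isomorphic to an adapted Poisson structure $\pi$, and $\pi_\h$ is an admissible Poisson structure.
\item[(b)] Every admissible Poisson structure is the restriction of an adapted Poisson structure.
\item[(c)] Two adapted Poisson structures are isomorphic if and only if their restrictions to $\h$ are equivalent.
\end{enumerate}
\end{theorem1}

\begin{proof}
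Part (a) follows from Lemmas \ref{lem:adapt} and \ref{lem:res}.

(b) Given $\beta$, choose an adapted $\gamma$ with $\gamma_\h=\beta$, by Lemma \ref{lem:res}, and put $\pi=\pi_\g+\gamma$. On a slice, the jet of $\gamma_Z$ along $C$ is tangent to $C$, and its coefficients are Casimirs of $\pi_\lf$. So the jet of $[\pi_Z,\pi_Z]$ is that of $[\gamma_Z,\gamma_Z]$. This jet is invariant, takes values in $\bigwedge^3\cc$, and restricts on $\h$ to $[\beta,\beta]=0$. Hence it vanishes. In particular, $[\pi,\pi]$ is flat at $0$.

Go through the remaining strata in order. At each one, add to $\pi$ the jet $G$ of Lemma \ref{lem:transversal}(b), extended as in Lemma \ref{lem:ext}(3). This changes neither the jets along the earlier strata nor the jet of any $\pi_Z$ along its center. At the end $\pi$ is still adapted, $\pi_\h=\beta$, and $[\pi,\pi]$ is flat along $\Sk$. Theorem 2(b) gives the required Poisson structure.

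(c) By Lemma \ref{lem:invariance}, it suffices to show that adapted Poisson structures $\pi,\pi'$ with $\pi_\h=\pi'_\h$ are isomorphic. By Lemma \ref{lem:res}, $\pi'_Z-\pi_Z$ is flat along $C$ for every slice. In particular, $\pi'-\pi$ is flat at $0$. At each further stratum, take the jet $F$ of Lemma \ref{lem:transversal}(a), extend it as in Lemma \ref{lem:ext}(3), and push $\pi'$ forward by $(u,v+F)$. Again, the jets along the earlier strata and the jets of all the $\pi'_Z$ along their centers are unchanged. At the end $\pi'-\pi$ is flat along $\Sk$, and Theorem 2(a) applies.
\end{proof}

\section{Application: the moduli of non-linearizable germs}

We first locate the linear structure in the classification.

\begin{corollary}
A Poisson germ with complex semisimple isotropy algebra of rank $r$ is linearizable if and only if its invariant $\beta$ is zero. This happens if and only if its rank is at most $\dim_\R\g-2r$ near the origin.
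\end{corollary}

\begin{proof}
The linear structure is adapted and restricts to $0$, and the only structure equivalent to $0$ is $0$. This proves the first claim.

Let $\pi$ be adapted, and let $h\in\h$ be small and off the root hyperplanes. The vectors $X_{u_\xi}$ and $X_{v_\xi}$ with $\xi\in\mm=\ttt^\perp$ span $\mm\times\mm$, by Step 1 in the proof of Lemma \ref{lem:transversal}. So the rank of $\pi$ at $h$ is $\dim_\R\g-2r+\operatorname{rank}\beta_h$. Such points are dense in $\h$, so the bound on the rank forces $\beta=0$. Conversely, $\pi_\g$ satisfies the bound.
\end{proof}

In rank two the Jacobi identity for $\beta$ is automatic, and the list of germs is explicit.

\begin{corollary}
Let $\g$ be complex semisimple of rank two, for example $\mathfrak{sl}_3(\C)$. The Poisson germs with isotropy algebra $\g$ are classified by the germs of real functions $b$ on $\h\cong\C^2$ that are flat along the root hyperplanes and satisfy $b(wh)=\det(w|_\ttt)\,b(h)$ for $w\in W$. Two functions give isomorphic germs exactly when the bivectors $b\,\partial_{a_1}\wedge\partial_{a_2}$ are related by $\Gamma$ and an admissible diffeomorphism.
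\end{corollary}

\begin{proof}
On a root hyperplane $\dim\cc_h\leq1$, so $\bigwedge^2\cc_h=0$ and admissibility means flatness. Every bivector of the form $b\,\partial_{a_1}\wedge\partial_{a_2}$ is Poisson.
\end{proof}

In higher rank the invariant can be an essentially arbitrary Poisson structure.

\begin{example}
Choose regular points $h_j\to0$ in $\h$, and product neighborhoods $U_j\times U'_j$ of them, with diameters tending to zero. Take these so small that their closures avoid the root hyperplanes and all their $W$-translates are disjoint. Let $\beta_j$ be any Poisson structure with compact support in $U'_j\subset\ttt$, and let $f_j$ be a bump function on $U_j$. If $\eps_j\to0$ fast enough, then
\[\beta=\sum_{w\in W}\sum_j\eps_j\,w_*\big(f_j(t)\,\beta_j(a)\big)\]
is smooth, Poisson, and flat along the root hyperplanes. It is therefore admissible. So every compactly supported Poisson structure on $\R^r$ appears, up to scale, in the invariant of a germ whose Taylor series is $\pi_\g$.
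\end{example}

\begin{example}
For $r\geq3$, the invariant need not be flat along the root hyperplanes. Let $h$ lie on the hyperplane of a root $\alpha$ and on no other, and let $\xi,\eta\in\cc_h$ be independent. Let $y$ be the component in $\cc_h\times\cc_h$ of a point of $\h$. Take a bump function $f$ of the variables $(y,\alpha^2)$, with small support around $h$, and sum $f\,\partial_\xi\wedge\partial_\eta$ over the orbit $W\cdot h$. Combining a sequence of such terms as in the previous example gives an admissible Poisson structure that is nonzero at singular points of $\h$ arbitrarily close to the origin.
\end{example}

\end{document}
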